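\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,indentfirst}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem*{Claim}{Claim}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\htop}{h_{\rm top}}
\newcommand{\Hol}{\operatorname{Hol}_\alpha}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cQ}{\mathcal Q}

\begin{document}

\title{Optimal entropy thresholds for three-dimensional flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
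\maketitle

\begin{abstract}
We prove that a $C^r$ ($r>1$) vector field on a closed three-dimensional manifold, possibly with singularities, has a finite and non-zero number of ergodic measures of maximal entropy whenever $\htop>\lambda/r$, where $\lambda$ is the smaller of its two asymptotic dilations. Finiteness can fail at equality. For non-singular vector fields, and for all $C^\infty$ ones, we show that the optimal entropy threshold for the finiteness of homoclinic classes is $\frac12(\htop+\lambda/r)$. Thus the spectral decomposition of $C^\infty$ surface diffeomorphisms does not extend to flows. Neither does uniqueness: a topologically mixing non-singular $C^\infty$ flow can have any finite number of ergodic measures of maximal entropy.

\medskip
\noindent\textbf{MSC Class:} 37A35; 37C10; 37C40; 37D25; 37D35
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Main results}

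Let $X$ be a vector field on a closed three-dimensional manifold $M$, with flow $\varphi=\{\varphi^t\}$. An invariant probability measure $\mu$ is a \emph{measure of maximal entropy} (MME) if $h(X,\mu)=\htop(X)$. More generally, it is an \emph{equilibrium state} of a continuous function $\vartheta$ if it attains the pressure
$$P(\vartheta):=\sup_\mu\Big(h(X,\mu)+\int\vartheta\,d\mu\Big).$$
The asymptotic dilations of $X$ are
$$\lambda^\pm(X):=\lim_{t\to+\infty}\frac1t\log\sup_x\|D\varphi^{\pm t}_x\|,\qquad \lambda_{\min}(X):=\min\{\lambda^+(X),\lambda^-(X)\}.$$
The regularity $r\in(1,\infty]$ need not be an integer, and $1/\infty=0$.

For a $C^\infty$ surface diffeomorphism with positive entropy, Buzzi--Crovisier--Sarig \cite{BCS22} proved three things. There are finitely many ergodic MMEs. For each $\chi>0$, only finitely many homoclinic classes have entropy above $\chi$. Under topological transitivity the MME is unique.

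Zang \cite{Zan25} carried the first statement over to non-singular $C^r$ three-dimensional flows with $\htop(X)>\lambda_{\min}(X)/r$. He left open the other two statements and the sharpness of this bound. For $C^\infty$ flows, singularities were later allowed by Li--Liu \cite{LiL26} and by Buzzi--Crovisier--Lima--Luo--Yang \cite{BCLLY26}. For non-singular $C^\infty$ flows, Burguet--Luo--Yang \cite{BLY25} obtained the second statement for $\chi>\htop(X)/2$.

We first remove the non-singularity assumption in every regularity.

\begin{theoremalph}\label{thmA}
Let $X$ be a $C^r$ ($1<r\le\infty$) vector field on a closed three-dimensional manifold, possibly with singularities. If $\htop(X)>\lambda_{\min}(X)/r$, then the set of ergodic MMEs is finite and non-empty. The same holds for the ergodic equilibrium states of any H\"older function $\vartheta$ with
\begin{equation}\label{gap}
P(\vartheta)>\max_\mu\int\vartheta\,d\mu+\frac{\lambda_{\min}(X)}r .
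\end{equation}
\end{theoremalph}

\begin{Remark}
For $r=\infty$, finiteness of equilibrium states was known when $\sup\vartheta-\inf\vartheta<\htop(X)$ \cite[Theorem D]{LiL26}, and earlier for non-singular flows with $\htop(X)/2$ on the right \cite[Corollary G]{BLY25}. Both conditions imply \eqref{gap}.
\end{Remark}

The next result concerns measures whose entropy is not maximal. Homoclinic classes of measures are recalled in Section \ref{sec:homoclinic}.

\begin{theoremalph}\label{thmB}
Let $X$ be a $C^r$ ($1<r\le\infty$) vector field on a closed three-dimensional manifold. Write $H=\htop(X)$ and $\lambda=\lambda_{\min}(X)$, and assume $H>\lambda/r$. If $X$ is non-singular, or if $H\ge\lambda/(r-1)$, then for every
$$\chi>\frac12\Big(H+\frac\lambda r\Big)$$
the ergodic measures with entropy at least $\chi$ belong to finitely many homoclinic classes. In the remaining case the same holds for every $\chi$ larger than
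$$H\cdot\frac{\lambda/(r-1)+\lambda/r}{\lambda/(r-1)+H},$$
a number which is smaller than $H$.
\end{theoremalph}

\begin{Remark}
For $r=\infty$ the first case always applies, so \cite[Theorem F]{BLY25} holds with singularities. The second case only concerns singular vector fields with $\lambda/r<H<\lambda/(r-1)$. We do not know whether the first threshold is valid there.
\end{Remark}

The bound in Theorem \ref{thmA} and the first threshold in Theorem \ref{thmB} are optimal, including the strictness of the inequalities.

\begin{theoremalph}\label{thmC}
Let $1<r\le\infty$ and $0<H<\lambda$. There is a non-singular $C^r$ vector field $X$ on a closed three-dimensional manifold, with $\htop(X)=H$ and $\lambda^+(X)=\lambda^-(X)=\lambda$, which has infinitely many ergodic measures, no two homoclinically related, each of entropy exactly
$$\min\Big\{H,\ \frac12\Big(H+\frac\lambda r\Big)\Big\}.$$
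\end{theoremalph}

\begin{Remark}\noindent
\begin{enumerate}
\item For $r<\infty$ and $H=\lambda/r$ we get infinitely many ergodic MMEs with $\htop(X)=\lambda_{\min}(X)/r$. This answers the question of sharpness raised in \cite{Zan25}. It does not settle the corresponding conjecture of \cite{BCS22} for surface diffeomorphisms.
\item For $r=\infty$ we get infinitely many homoclinic classes with entropy $\htop(X)/2$. So the factor $1/2$ in \cite{BLY25} cannot be lowered, and the second statement of Buzzi--Crovisier--Sarig is false for flows.
\end{enumerate}
\end{Remark}

The third statement is false for flows too, although on surfaces it holds even in class $C^{1+\alpha}$, in the form ``at most one MME'' (Lin--Tian \cite{LiT26}).

\begin{theoremalph}\label{thmD}
For every $N\ge1$ there is a topologically mixing non-singular $C^\infty$ flow with positive entropy on a closed three-dimensional manifold which has exactly $N$ ergodic MMEs. None of them is weakly mixing.
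\end{theoremalph}

Let us describe what we take from earlier work. Splitting a limit of ergodic measures into a geometric and a neutral part goes back to \cite{BCS22b}. The reparametrization lemma, a variant of Yomdin's \cite{Yom87}, and its use to reach the bound $\lambda/r$ are due to Burguet \cite{Bur12,Bur24}. Passing from the unstable to the stable direction through the Jacobian is an idea of \cite{BCS25}, also used in \cite{Zan25}. Obtaining homoclinic relations from long stable and unstable manifolds, each present more than half of the time, is the strategy of \cite{BLY25}.

Our entropy estimate puts no condition on the limit measure, which may charge arbitrary singularities. It also shows that the forward and backward losses are governed by the same integral, which gives the exact threshold. The examples use Wilson's plugs \cite{Wil66}, and the oscillations near a tangency familiar from \cite{Mis73,Buz14}.

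\subsection{Outline of the proofs}

\paragraph{Step 1. Entropy along unstable curves.}
We bound the entropy of an ergodic measure by a distortion cost plus the entropy of a finite process. The process records the position of the orbit only at times when the unstable manifold is long (Section \ref{sec:curves}).

\paragraph{Step 2. Passing to the limit.}
We apply this bound to a sequence of measures, in both time directions. If some ergodic component of the limit sees long unstable and long stable manifolds, the measures are homoclinically related. Otherwise the two bounds compete for the available time (Section \ref{sec:limit}). This is Theorem \ref{main}, from which Theorems \ref{thmA} and \ref{thmB} follow.

\paragraph{Step 3. Examples.}
In Theorem \ref{thmC}, orbits follow a horseshoe and then its inverse for equal times, and plugs remove the connections between different such families. In Theorem \ref{thmD}, plugs trap the unstable sets of $N$ horseshoes. These sets are too thin for mixing to be lost (Section \ref{sec:examples}).

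\section{Preliminaries}

We embed $M$ in a Euclidean space and use the induced metric. Unless another map is specified, invariance and ergodicity refer to the flow, and invariant measures are probabilities.

\subsection{Entropy and Lyapunov exponents}

Let $\lambda_1\ge\lambda_2\ge\lambda_3$ be the Lyapunov exponents of the flow, repeated according to multiplicity. The number $\lambda^+(X)$ is the supremum of $\lambda_1$ over ergodic measures, and $\lambda^-(X)$ is that of $-\lambda_3$ \cite{Sch98}.

Let $p>0$ and let $\nu$ be ergodic for $\varphi^p$. If $\nu$ charges the singular set, it is a Dirac mass. Otherwise recurrence shows that the direction of $X$ has exponent zero. So if $h(\varphi^p,\nu)>0$, Ruelle's inequality gives
\begin{equation}\label{ruelle}
\lambda_1>\lambda_2=0>\lambda_3,\qquad h(\varphi^p,\nu)\le p\min\{\lambda_1,-\lambda_3\}.
\end{equation}
We then write the Oseledets splitting as $E^u\oplus\RR X\oplus E^s$. An ergodic measure of the flow is ergodic for $\varphi^p$ for all but countably many $p$ \cite{PuS71}.

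\subsection{Invariant manifolds and homoclinic classes}\label{sec:homoclinic}

For an ergodic measure with positive entropy, almost every $x$ has strong unstable and stable manifolds $W^{uu}(x)$ and $W^{ss}(x)$, which are $C^r$ curves \cite{Rue79}. Their saturations by the flow are denoted by $W^u(x)$ and $W^s(x)$.

Two such measures are \emph{homoclinically related} if there are sets $A$ and $B$, of positive measure for the first and the second respectively, such that for all $x\in A$ and $y\in B$, $W^u(x)$ meets $W^s(y)$ transversally and $W^u(y)$ meets $W^s(x)$ transversally. The classes of this relation are the \emph{homoclinic classes}.

The following theorem is \cite[Corollary 1.2]{BCL25} for non-singular flows, and \cite[Theorem B]{LiL26} or \cite[Corollary 1.6]{BCLLY26} in general. We only use it at the end of the proof of Theorem \ref{thmA}.

\begin{Theorem}\label{local}
Let $X$ be $C^r$ with $r>1$, and let $\vartheta$ be H\"older. Two homoclinically related ergodic equilibrium states of $\vartheta$ with positive entropy are equal.
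\end{Theorem}

We also need the Ledrappier--Young formula \cite{LeY85}; see \cite{Bro22} for $1<r<2$. Let $g$ be a $C^r$ diffeomorphism and $\nu$ a $g$-ergodic measure with a positive exponent. Let $\nu_x$ be its conditional measures for a measurable partition subordinate to the unstable manifolds. Let $B_n(x,\delta)$ be the set of $y\in W^{uu}(x)$ such that $g^iy$ and $g^ix$ are at distance less than $\delta$ along the leaf for $0\le i<n$. Then
\begin{equation}\label{LY}
h(g,\nu)=\lim_{\delta\to0}\liminf_{n\to\infty}-\frac1n\log\nu_x(B_n(x,\delta))\quad\text{for $\nu$-a.e. }x.
\end{equation}

\section{Finiteness of MMEs and of homoclinic classes}

Both finiteness theorems come from the following statement, which is proved in Section \ref{sec:limit}.

\begin{Theorem}\label{main}
Let $X$ be a $C^r$ vector field on $M$, with $1<r<\infty$. Write $H=\htop(X)$ and $\lambda=\lambda^+(X)$. Put $\widehat H=H$ if $X$ is non-singular, and $\widehat H=\max\{H,\lambda/(r-1)\}$ otherwise. Let $\nu_k$ be ergodic measures with $\nu_k\to\mu$ and $h(X,\nu_k)\to h>\lambda/r$.

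For every $\eta>0$ there are $t\in[0,1]$ and invariant measures $\mu_0,\mu_1$ with $\mu=(1-t)\mu_1+t\mu_0$ such that:
\begin{enumerate}
\item[(1)] $h\le(1-t)\,h(X,\mu_1)+t\lambda/r+\eta$;
\item[(2)] either $h\le t(\widehat H+\lambda/r)+\eta$, or there is a subsequence of $(\nu_k)$ whose terms are pairwise homoclinically related.
\end{enumerate}
\end{Theorem}

In the next two proofs we may reverse time, so we assume $\lambda_{\min}(X)=\lambda^+(X)=\lambda$. If $r=\infty$, we replace it by a finite $r$ so large that the hypotheses still hold.

\begin{proof}[Proof of Theorem \ref{thmA} assuming Theorem \ref{main}]
MMEs are the case $\vartheta=0$. Write $P=P(\vartheta)$, and let $\Delta>0$ be the difference of the two sides of \eqref{gap}. Take any ergodic measures $\nu_k$ with $h(X,\nu_k)+\int\vartheta\,d\nu_k\to P$. Along a subsequence, $\nu_k\to\mu$ and $h(X,\nu_k)\to h=P-\int\vartheta\,d\mu>\lambda/r$. By (1),
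$$P\le(1-t)\Big(h(X,\mu_1)+\int\vartheta\,d\mu_1\Big)+t\Big(\frac\lambda r+\int\vartheta\,d\mu_0\Big)+\eta\le P-t\Delta+\eta .$$
Hence $t\le\eta/\Delta$. Since $(1-t)h(X,\mu_1)\le h(X,\mu)$, letting $\eta\to0$ in (1) gives $h\le h(X,\mu)$. So $\mu$ is an equilibrium state, and so are almost all its ergodic components.

If there were infinitely many ergodic equilibrium states, we could take the $\nu_k$ to be distinct ones. They have positive entropy by \eqref{gap}. For small $\eta$ the inequality in (2) fails, since $t\le\eta/\Delta$ and $h>0$. So two of the $\nu_k$ are homoclinically related, contrary to Theorem \ref{local}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB} assuming Theorem \ref{main}]
In both cases the threshold equals
$$h_*=\frac{\widehat H\cdot H+H\cdot\lambda/r}{\widehat H+H}\in(\lambda/r,H).$$
Suppose that $\nu_k$ are ergodic, pairwise not homoclinically related, and have entropy at least $\chi>h_*$. Along a subsequence, Theorem \ref{main} applies with some $h\ge\chi$ and gives
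$$h\le H-t(H-\lambda/r)+\eta,\qquad h\le t(\widehat H+\lambda/r)+\eta .$$
Multiply these by $\widehat H+\lambda/r$ and $H-\lambda/r$ respectively, and add. The result is $h\le h_*+\eta$, which is false for small $\eta$.
\end{proof}

\section{Entropy estimation along unstable curves}\label{sec:curves}

In this section $g$ is a $C^r$ diffeomorphism of $M$, and $r=q+\alpha<\infty$ with $q\ge1$ an integer and $0<\alpha\le1$.

\subsection{Bounded curves}

Let $\Hol$ denote the $\alpha$-H\"older seminorm. For a vector-valued map $v$ on $[-1,1]$, put
$$|v|_*:=\max\big\{\|v'\|_\infty,\dots,\|v^{(q-1)}\|_\infty,\ \Hol(v^{(q-1)})\big\}.$$
A $C^{q,\alpha}$ curve $\gamma:[-1,1]\to M$ is \emph{bounded} if $\min|\gamma'|>0$ and $|\gamma'|_*\le\frac1{10}\min|\gamma'|$. The \emph{size} of a curve is $\ell(\gamma):=\max|\gamma'|$, and its \emph{center} is $\gamma(0)$. A \emph{piece} of $\gamma$ is a curve $\gamma\circ\theta$, where $\theta:[-1,1]\to[-1,1]$ is affine and non-constant.

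Pieces of bounded curves are bounded. The derivative of a bounded curve oscillates by at most $\frac15\min|\gamma'|$. Therefore
\begin{equation}\label{straight}
\min|\gamma'|\ge\tfrac56\ell(\gamma),\qquad|\gamma(t)-\gamma(t')|\ge\tfrac45\ell(\gamma)\,|t-t'|.
\end{equation}

The next lemma is a form of Burguet's reparametrization lemma \cite{Bur12,Bur24}. We prove it in the Appendix.

\begin{Lemma}\label{reparam}
There is $C$, independent of $g$, such that the following holds for all $\varepsilon>0$ small enough in terms of $g$. Let $\gamma$ be a bounded curve of size at most $\varepsilon$, let $a\ge b$ be integers, and put $d=(a-b)/(r-1)$. The points $\gamma(t)$ with
$$\big\lceil\log\|Dg_{\gamma(t)}\|\big\rceil=a,\qquad\Big\lceil\log\frac{|(g\circ\gamma)'(t)|}{|\gamma'(t)|}\Big\rceil=b$$
are covered by at most $Ce^d$ pieces $\gamma\circ\theta$ such that $g\circ\gamma\circ\theta$ is bounded and has size at most $e^{b-d}\ell(\gamma)$.
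\end{Lemma}

Fix such an $\varepsilon$. Call a curve $\gamma$ \emph{unstable} if $\ell(g^{-n}\circ\gamma)$ tends to zero exponentially. Compact arcs of Pesin unstable manifolds are unstable. Let $G$ be the set of centers of bounded unstable curves with size in $[\varepsilon/2,\varepsilon]$. Bounded curves with size in this interval form a $C^1$-compact family, so $G$ is $\sigma$-compact.

\begin{Lemma}\label{cut}
Let $\gamma$ be a bounded unstable curve of size $\ell>\varepsilon$. The points of $\gamma$ outside $G$ are covered by two pieces of size at most $\varepsilon$. The points of $\gamma$ in a given set of diameter less than $\varepsilon$ are covered by one such piece.
\end{Lemma}

\begin{proof}
Put $\delta=\varepsilon/\ell$. For $|t|\le1-\delta$, the piece $s\mapsto\gamma(t+\delta s)$ has size in $[5\varepsilon/6,\varepsilon]$, so $\gamma(t)\in G$. The two remaining parameter intervals have length $\delta$. For the second assertion, \eqref{straight} shows that the parameters in question lie in an interval of length at most $2\delta$.
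\end{proof}

\subsection{Geometric times and entropy}\label{sec:data}

Let $\nu$ be $g$-ergodic, with exactly one positive exponent counted with multiplicity, and let $E^u$ be its unstable line field. Define almost everywhere
$$a=\lceil\log\|Dg\|\rceil,\qquad b=\lceil\log\|Dg|_{E^u}\|\rceil,\qquad d=\frac{a-b}{r-1},\qquad\psi=b-d=\frac{rb-a}{r-1},$$
$$u(x)=\inf_{n\ge0}\sum_{j=1}^n\psi(g^{-j}x)\in[-\infty,0].$$
Then
\begin{equation}\label{lindley}
u\circ g=\min\{0,u+\psi\},
\end{equation}
and $u$ is finite almost everywhere if $\int\psi\,d\nu>0$. In the proof below, $\varepsilon e^u$ bounds the size of the curves produced by Lemma \ref{reparam}.

Let $\cQ$ be a finite partition of $M$ into sets of diameter less than $\varepsilon$. Put
$$c(x)=\begin{cases}\text{the atom of $\cQ$ containing $x$}&\text{if }u(x)=0\text{ and }x\in G,\\ *&\text{otherwise.}\end{cases}$$
Let $\cA$ be the finite partition according to the values of $(a,b,c)$.

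\begin{Proposition}\label{entropy}
We have $\displaystyle h(g,\nu)\le h(g,\nu,\cA)+\int d\;d\nu+\log(2C)$.
\end{Proposition}

\begin{proof}
If $\int\psi\,d\nu\le0$, Ruelle's inequality gives $h(g,\nu)\le\int b\,d\nu\le\int d\;d\nu$. So assume that $u$ is finite almost everywhere, and fix $\eta>0$.

By \eqref{LY} and the theorems of Birkhoff and Shannon--McMillan--Breiman, there are $\delta,K>0$ and a set $Y$ of positive measure such that, for all large $n$ and all $y\in Y$,
$$u(y)\ge-K,\qquad\nu_y(B_n(y,\delta))\le e^{-n(h(g,\nu)-\eta)},\qquad\sum_{i<n}d(g^iy)\le n\Big(\int d\;d\nu+\eta\Big),$$
and $Y$ meets at most $e^{n(h(g,\nu,\cA)+\eta)}$ atoms of $\cA^n=\bigvee_{i<n}g^{-i}\cA$.

An unstable manifold is a countable union of bounded curves of size at most $\varepsilon e^{-K}$. Hence there are a point $x$, such a curve $\sigma\subset W^{uu}(x)$, and a set $Y'\subset Y\cap\sigma$ with $\nu_x(Y')>0$ and $\nu_y=\nu_x$ for $y\in Y'$.

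Fix an atom $A$ of $\cA^n$ which meets $Y'$. For $i<n$, let $a_i,b_i,c_i,d_i,\psi_i$ be the values of our functions on $g^iA$. Put $u_0=-K$ and $u_{i+1}=\min\{0,u_i+\psi_i\}$. By \eqref{lindley}, $u(g^iy)\ge u_i$ for $y\in Y'\cap A$.

\begin{Claim}
For $0\le i<n$, the set $Y'\cap A$ is covered by at most $(2C)^ie^{d_0+\dots+d_{i-1}}$ pieces $\sigma'$ of $\sigma$ such that $\ell(g^j\circ\sigma')\le\varepsilon$ for $j\le i$, and $g^i\circ\sigma'$ is bounded with size at most $\varepsilon e^{u_i}$.
\end{Claim}

For $i=0$ take $\sigma$. Suppose that the claim holds for some $i<n-1$. Apply Lemma \ref{reparam} with $(a_i,b_i)$ to each $g^i\circ\sigma'$. This gives at most $Ce^{d_i}$ pieces, whose images under $g$ are bounded with size at most $\varepsilon e^{u_i+\psi_i}$. An image of size at most $\varepsilon$ has size at most $\varepsilon e^{u_{i+1}}$, and we keep it.

If an image has size larger than $\varepsilon$, then $u_{i+1}=0$, so $u=0$ on $g^{i+1}(Y'\cap A)$. This set is then disjoint from $G$ if $c_{i+1}=*$, and is contained in one atom of $\cQ$ otherwise. In either case Lemma \ref{cut} replaces the image by at most two pieces of size at most $\varepsilon=\varepsilon e^{u_{i+1}}$. The claim follows.

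Take $i=n-1$, and cut each piece into $\lceil3\varepsilon/\delta\rceil$ equal parts. A part which contains $y\in Y'$ lies in $B_n(y,\delta)$. Summing over $A$, we get
$$0<\nu_x(Y')\le\lceil3\varepsilon/\delta\rceil\,(2C)^n\exp\Big[n\Big(h(g,\nu,\cA)+\int d\;d\nu-h(g,\nu)+3\eta\Big)\Big]$$
for all large $n$. Let $n\to\infty$ and then $\eta\to0$.
\end{proof}

\section{Geometric and neutral components: proof of Theorem \ref{main}}\label{sec:limit}

We keep the notation of Theorem \ref{main} and assume that all $\nu_k$ have positive entropy.

\begin{Lemma}\label{nosource}
We have $\lambda_2(x)\le0$ for $\mu$-almost every $x$ with $X(x)\ne0$.
\end{Lemma}

\begin{proof}
Otherwise some ergodic component $\mu'$ of $\mu$ is carried by non-singular points of $\operatorname{supp}\mu$ and has two positive exponents. For a $\mu'$-typical $x$, the strong unstable manifold is a surface transverse to $X(x)$. Its saturation by the flow contains a neighborhood $O$ of $x$, and the backward time averages of every point of $O$ converge to $\mu'$. For large $k$ we have $\nu_k(O)>0$, so $\nu_k=\mu'$. This contradicts \eqref{ruelle}.
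\end{proof}

\subsection{The limit process}

Take a large $p$ such that every $\nu_k$ is ergodic for $g=\varphi^p$. We write $o(1)$ for any quantity whose absolute value is bounded by a function of $p$ which tends to zero and depends only on $X$, $r$ and $\mu$. By the definition of $\lambda$ and the subadditive ergodic theorem,
\begin{equation}\label{kingman}
\begin{gathered}
\frac1p\log\sup_x\|Dg_x\|=\lambda+o(1),\qquad\frac1p\int\log\|Dg\|\,d\mu=\int\lambda_1\,d\mu+o(1),\\
\frac1p\int\log\|Dg^{-1}\|\,d\mu=-\int\lambda_3\,d\mu+o(1).
\end{gathered}
\end{equation}

Choose $\varepsilon$ in Lemma \ref{reparam} for both $g$ and $g^{-1}$, and choose $\cQ$ with $\mu(\partial\cQ)=0$. Section \ref{sec:data} attaches to $\nu_k$-almost every $x$ the data $E^u,a,b,u,c$. Applied to $g^{-1}$, it attaches data $E^s,\bar a,\bar b,\bar u,\bar c$. The tuple
$$z(x)=(x;\ E^u,a,b,u,c;\ E^s,\bar a,\bar b,\bar u,\bar c)$$
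lies in a compact metrizable space $\mathcal Z$ which does not depend on $k$. Here the lines range over the projective tangent bundle, $u$ and $\bar u$ range over $[-\infty,0]$, and the remaining data range over finite sets.

Let $m_k$ be the law on $\mathcal Z^\ZZ$ of the sequence $(z(g^nx))_{n\in\ZZ}$ under $\nu_k$. Along a subsequence, $m_k$ converges to a shift-invariant measure $m$. We write $x_n,E^u_n,a_n,\dots$ for the coordinates, and omit the index $0$ in integrals. The following conditions are closed, so they hold $m$-almost surely, as do their analogues for $g^{-1}$:
\begin{itemize}
\item $x_{n+1}=g(x_n)$ and $E^u_{n+1}=Dg(E^u_n)$;
\item $a_n-\log\|Dg_{x_n}\|$ and $b_n-\log\|Dg|_{E^u_n}\|$ belong to $[0,1]$;
\item $u_{n+1}=\min\{0,u_n+\psi_n\}$;
\item if $c_n\neq*$, then $u_n=0$ and $x_n$ lies in the closure of the atom $c_n$.
\end{itemize}

Let $m=\int e\,d\PP(e)$ be the ergodic decomposition. The law $\mu_e$ of $x_0$ under $e$ is $g$-ergodic, and $\int\mu_e\,d\PP=\mu$. Let $\lambda_i(e)$ be the exponents of $\mu_e$ per unit of flow time, and put
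$$h(e)=\frac1ph(g,\mu_e)\le H,\qquad\chi^u(e)=\frac1p\int\log\|Dg|_{E^u}\|\,de,\qquad\chi^s(e)=\frac1p\int\log\|Dg|_{E^s}\|\,de .$$
By Birkhoff's theorem in both time directions, $\chi^u(e)$ is one of the $\lambda_i(e)$, and $E_0^u$ lies $e$-almost surely in the corresponding Oseledets space. The same holds for $\chi^s(e)$ and $E^s_0$. The \emph{forward} and \emph{backward geometric components} are the elements of
$$\cG^u=\{e:\ e(c_0\ne*)>0,\ h(e)>r/p\},\qquad\cG^s=\{e:\ e(\bar c_0\ne*)>0,\ h(e)>r/p\}.$$

\begin{Lemma}\label{twobounds}
We have
\begin{align}
h&\le\int_{\cG^u}h(e)\,d\PP+\frac1{r-1}\int(\lambda_1-\chi^u)\,d\PP+o(1),\label{forward}\\
h&\le\int_{\cG^s}h(e)\,d\PP+\frac1{r-1}\int(\chi^s-\lambda_3)\,d\PP+o(1).\label{backward}
\end{align}
\end{Lemma}

\begin{proof}
The entropy of a stationary process with values in a fixed finite set is upper semicontinuous, and it is the average of the entropies of the ergodic components. Let $\mathfrak h(e)$ be the entropy of the process $(a_n,b_n,c_n)$ under $e$. Proposition \ref{entropy} gives
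$$ph\le\int\mathfrak h(e)\,d\PP+\int d\;dm+\log(2C).$$
The pair $(a_n,b_n)$ takes $O(p^2)$ values. Since $\mu(\partial\cQ)=0$, the symbol $c_n$ is almost surely determined by $x_n$ and by whether $c_n=*$. So $\mathfrak h(e)\le ph(e)+O(\log p)$, and $\mathfrak h(e)\le O(\log p)$ if $e(c_0\ne*)=0$. In particular, $\mathfrak h(e)\le O(\log p)$ outside $\cG^u$. Finally, \eqref{kingman} gives
$$\frac1p\int(a-b)\,dm=\int(\lambda_1-\chi^u)\,d\PP+o(1).$$
This proves \eqref{forward}. The same argument for $g^{-1}$ proves \eqref{backward}.
\end{proof}

\subsection{Entropy estimation of the neutral components}

Let $\rho$ be a shift-invariant measure for which $u_0$ is almost surely finite and $u_1=\min\{0,u_0+\psi_0\}$. Then
\begin{equation}\label{balance}
\int\psi\,d\rho=\int(u+\psi)^+\,d\rho\ge0 .
\end{equation}
Indeed, $u_1-u_0=\psi_0-(u_0+\psi_0)^+$ is bounded. Its integral is zero, as one sees by replacing $u$ with $\max\{u,-K\}$ and using dominated convergence as $K\to\infty$.

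\begin{Lemma}\label{direction}
For almost every $e\in\cG^u$, the identity \eqref{balance} holds for $\rho=e$, and $\chi^u(e)=\lambda_1(e)$. For almost every $e\in\cG^s$, we have $\chi^s(e)=\lambda_3(e)$.
\end{Lemma}

\begin{proof}
The event $u_0>-\infty$ is invariant. It has positive measure for $e\in\cG^u$, hence full measure. So \eqref{balance} applies, and gives
$$r\int b\,de\ge\int a\,de\ge p\lambda_1(e)\ge ph(e)>r.$$
Thus $p\chi^u(e)\ge\int b\,de-1>0$. By \eqref{ruelle}, $\lambda_1(e)$ is the only positive exponent. The second assertion is symmetric.
\end{proof}

Let $\cN$ be the complement of $\cG^u$, and put $t=\PP(\cN)$.

\begin{Lemma}\label{budget}
We have $\displaystyle\frac1{r-1}\int(\lambda_1-\chi^u)\,d\PP\le\frac{t\lambda}r+o(1)$.
\end{Lemma}

\begin{proof}
By \eqref{ruelle} and \eqref{kingman},
$$(r-1)\int\psi\,d\nu_k\ge p\big(r\,h(X,\nu_k)-\lambda+o(1)\big),$$
which is positive for large $p$ and $k$. So $m_k$ satisfies \eqref{balance}. The functions $\psi$ and $(u+\psi)^+$ are continuous on $\mathcal Z$, so $m$ satisfies the same identity. Subtracting the identities for $e\in\cG^u$, we get
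$$\int_\cN\Big(\int\psi\,de\Big)d\PP=\int_\cN\Big(\int(u+\psi)^+de\Big)d\PP\ge0 .$$
Since $(r-1)\psi=rb-a$, this implies $\int_\cN\chi^u\,d\PP\ge\frac1r\int_\cN\lambda_1\,d\PP-\frac1p$. By Lemma \ref{direction},
$$\int(\lambda_1-\chi^u)\,d\PP=\int_\cN(\lambda_1-\chi^u)\,d\PP\le\frac{r-1}r\int_\cN\lambda_1\,d\PP+\frac1p\le\frac{r-1}r\,t\lambda+\frac1p .\qedhere$$
\end{proof}

Define
$$(1-t)\mu_1=\frac1p\int_0^p\varphi^s_*\Big(\int_{\cG^u}\mu_e\,d\PP\Big)ds,\qquad t\mu_0=\frac1p\int_0^p\varphi^s_*\Big(\int_{\cN}\mu_e\,d\PP\Big)ds,$$
taking $\mu_0=\mu_1=\mu$ if $t\in\{0,1\}$. These measures are flow-invariant and decompose $\mu$. Moreover, $(1-t)h(X,\mu_1)=\int_{\cG^u}h(e)\,d\PP$. For large $p$, assertion (1) of Theorem \ref{main} now follows from \eqref{forward} and Lemma \ref{budget}.

\subsection{The homoclinic alternative}

We prove assertion (2), distinguishing two cases.

\paragraph{Case 1: $\PP(\cG^u\cap\cG^s)=0$.}
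Each $\nu_k$ has middle exponent zero, so
$$\int\log|\det Dg|\,dm_k=\int\big(\log\|Dg|_{E^u}\|+\log\|Dg|_{E^s}\|\big)\,dm_k.$$
The integrands are continuous. In the limit, $\int(\lambda_1+\lambda_2+\lambda_3)\,d\PP=\int(\chi^u+\chi^s)\,d\PP$, that is,
$$\int(\chi^s-\lambda_3)\,d\PP=\int(\lambda_1-\chi^u)\,d\PP+\int\lambda_2\,d\PP .$$
Let $t'$ be the $\mu$-measure of the singular set. By Lemma \ref{nosource}, $\int\lambda_2\,d\PP\le t'\lambda$. The singular components have zero entropy, so they lie in $\cN\setminus\cG^s$. Hence $\PP(\cG^s)\le t-t'$. Now \eqref{backward} and Lemma \ref{budget} give
$$h\le(t-t')H+\frac{t\lambda}r+\frac{t'\lambda}{r-1}+o(1)\le t\Big(\widehat H+\frac\lambda r\Big)+o(1).$$
For large $p$ this is the first alternative in (2).

\paragraph{Case 2: $\PP(\cG^u\cap\cG^s)>0$.}
For almost every $e$ in this intersection, Lemma \ref{direction} shows that $E^u_0$, $X(x_0)$ and $E^s_0$ span $T_{x_0}M$ almost surely. By ergodicity, $e(c_0\ne*,\ \bar c_j\ne*)>0$ for some $j\in\ZZ$. So for some $j$, the support of $m$ contains a point at which $c_0\ne*$, $\bar c_j\ne*$, and $E^u_0$, $X(x_0)$, $E^s_0$ span the tangent space. Let $(x,E,F)$ be the value of $(x_0,E^u_0,E^s_0)$ at this point.

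Every neighborhood of the point has positive $m_k$-measure for large $k$. Let $\Gamma$ be the $C^1$-compact family of bounded curves with size in $[\varepsilon/2,\varepsilon]$. Given a neighborhood $O$ of $(x,E,F)$, we obtain for large $k$ sets $Y_k$ with $\nu_k(Y_k)>0$ such that each $y\in Y_k$ has the following properties:
\begin{itemize}
\item $(y,E^u(y),E^s(y))\in O$;
\item $y$ is the center of a curve $\gamma^u_y\in\Gamma$ contained in $W^{uu}(y)$ and tangent to $E^u(y)$;
\item $y$ is the center of a curve $\gamma^s_y\in g^{-j}\circ\Gamma$ contained in $W^{ss}(y)$ and tangent to $E^s(y)$.
\end{itemize}

If $O$ is small enough, then for any two such points $y,y'$, the surface swept out by $\gamma^u_y$ under the flow meets $\gamma^s_{y'}$ transversally. To see this, suppose that it fails for a sequence of shrinking neighborhoods. Extract $C^1$ limits of the two curves. The limits are centered at $x$ and tangent to $E$ and $F$, so they do have a transverse intersection at $x$. Such an intersection persists under $C^1$ perturbation, a contradiction.

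Hence $\nu_k$ and $\nu_l$ are homoclinically related for all large $k$ and $l$ in our subsequence. This completes the proof of Theorem \ref{main}. \qed

\section{Optimality and non-uniqueness}\label{sec:examples}

\subsection{Suspensions with plugs}

Let $f_0$ be a $C^\infty$ diffeomorphism of a closed surface $\Sigma$. Let $V$ be a $C^r$ vector field on $\Sigma$ with time-one map $v$, and put $f=f_0\circ v$. On
$$M=\Sigma\times[0,1]\,/\,(y,1)\sim(f_0y,0)$$
consider the vector field $\partial_z+\zeta_0(z)V$, where $\zeta_0$ is smooth, supported in $(\frac34,1)$, and has integral one. Its return map to $\Sigma\times\{0\}$ is $f$.

A \emph{plug}, in the style of Wilson \cite{Wil66}, is given by the following data:
\begin{itemize}
\item an embedded closed annulus $A\subset\Sigma$ with coordinates $(s,\theta)$, where $\theta$ is the angle;
\item a smooth function $\kappa(s)\in[0,1]$, equal to $1$ near $\partial A$;
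\item an interval of heights in $(0,\frac34)$, and smooth functions $\zeta(z)\in[0,1]$ and $\omega(z)$ supported in its interior. With respect to its midpoint, $\zeta$ is even and $\omega$ is odd. We require that $\zeta=1$ at exactly two points, and that $\omega\ne0$ there.
\end{itemize}
Over $A$ and at these heights, we replace $\partial_z$ by
$$\big(1-(1-\kappa(s))\zeta(z)\big)\,\partial_z+(1-\kappa(s))\,\omega(z)\,\partial_\theta .$$
This field does not vanish, and it preserves $s$. An orbit entering at $(s,\theta)$ with $\kappa(s)=0$ never leaves. If $\kappa(s)>0$, by symmetry it leaves at the same $(s,\theta)$, with the delay
$$\tau_A(\kappa(s)),\qquad\text{where}\quad\tau_A(\kappa)=\int\Big(\frac1{1-(1-\kappa)\zeta(z)}-1\Big)dz .$$
The function $\tau_A:[0,1]\to[0,\infty]$ is continuous and decreasing, with $\tau_A(0)=\infty$ and $\tau_A(1)=0$.

Insert finitely many plugs at disjoint heights, and call the resulting non-singular $C^r$ vector field $X$. Let $\tau:\Sigma\to[0,\infty]$ be the sum of the delays. It is continuous, and we call $Z=\{\tau=\infty\}$ the \emph{trapped set}. On $\Sigma\setminus Z$ the return map is still $f$, and the return time is $1+\tau$.

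\begin{Lemma}\label{plug}
An ergodic measure of $X$ is of one of two types.
\begin{enumerate}
\item It is carried by a closed orbit inside a plug, and all its exponents are zero.
\item It is the suspension of an $f$-ergodic measure $\nu$ with $\int\tau\,d\nu<\infty$. Its entropy and its exponents transverse to the flow are those of $\nu$ divided by $1+\int\tau\,d\nu$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The height does not decrease along orbits. So a recurrent orbit which misses $\Sigma\times\{0\}$ has constant height, and is a circle in $\{\kappa=0,\ \zeta=1\}$ for some plug. There $\kappa'=\zeta'=0$, so in the coordinates $(s,\theta,z)$ the matrix $DX$ is constant and nilpotent. All other ergodic measures are suspensions. For them we use Abramov's formula, and the fact that the cocycle induced on $TM/\RR X$ between returns is $Df$.
\end{proof}

\subsection{Proof of Theorem \ref{thmC}}

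Choose an integer $D\ge3$ so large that $L:=D^{\lambda/H}\ge10^4D$. We construct an example with $\log D$ and $\log L$ in place of $H$ and $\lambda$. Multiplying the vector field by $H/\log D$ then gives the theorem. The required entropy is
$$h_0=\min\Big\{\log D,\ \frac12\Big(\log D+\frac{\log L}r\Big)\Big\}.$$

\paragraph{The map $f_0$.}
Consider two sets of $D$ digits each,
$$\Delta_1=\{0,10\}\cup\{50,60,\dots,10D+20\},\qquad\Delta_2=\{10D+30,10D+40,\dots,20D+20\}.$$
Let $J=[-1,1]$ and $T_i(x)=(x+i)/L$. The intervals $T_i(J)$, for $i\in\Delta_1\cup\Delta_2$, are disjoint and lie in $[-0.01,0.01]$. Put $J_i=[-1,(10D+25)/L]$ for $i\in\Delta_1$, and $J_i=J$ for $i\in\Delta_2$. Thus $T_{i'}(J)\subset J_i$, except when $i'\in\Delta_2$ and $i\in\Delta_1$, in which case these sets are disjoint.

Take two disjoint copies $S^+,S^-$ of $J\times J$ in $\Sigma=\mathbb T^2$, with compatible orientations. Put $I=[\frac14,\frac34]$, and prescribe $f_0$ on the following rectangles:
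$$\begin{array}{lll}
R_i^+=T_i(J)\times J_i\subset S^+, & (x,y)\mapsto(T_i^{-1}x,\,T_iy)&\in S^+,\\[2pt]
R^+=I\times J\subset S^+, & (x,y)\mapsto(x,y)&\in S^-,\\[2pt]
R_i^-=J\times T_i(J_i)\subset S^-, & (x,y)\mapsto(T_ix,\,T_i^{-1}y)&\in S^-,\\[2pt]
R^-=[-0.1,0.1]\times[-0.8,-0.7]\subset S^-, & (x,y)\mapsto(y+\frac34-x,\,-\frac14-x)&\in S^+.
\end{array}$$
The rectangles are disjoint, their images are disjoint, and the maps are affine and preserve orientation. So they extend to a $C^\infty$ diffeomorphism $f_0$ of $\Sigma$. Let $\cD$ be the union of the rectangles.

Let $\Omega^\pm$ be the maximal invariant set in $\bigcup_iR_i^\pm$. On $\Omega^+$, the map is conjugate to the shift in which a digit of $\Delta_2$ is never followed by a digit of $\Delta_1$. On $\Omega^-$ it is conjugate to the inverse of this shift. Both sets have entropy $\log D$ and exponents $\pm\log L$. The two sets of digits serve to make the number of words of length $n$ equal to $(n+1)D^n$. The factor $n+1$ will let us reach $h_0$ exactly.

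\paragraph{The shear and the main plug.}
Choose disjoint closed intervals $I_l\subset[0.4,0.6]$, $l\ge1$, converging to a point, and affine bijections $s_l:I_l\to[-3,3]$. Fix smooth functions $\rho_1,\rho_2:\RR\to[0,1]$ as follows. The function $\rho_1$ equals $1$ on $[-2,2]$ and is supported in $(-3,3)$. The function $\rho_2$ equals $1$ on $[-1,1]$ and is positive exactly on $(-2,2)$.

Fix also a smooth function $w:[0,1]\to[25,35]$, equal to $25$ near the endpoints, such that $w^{-1}([29,34])$ consists of two intervals, each mapped affinely onto $[29,34]$. Put $w_N(s)=w(Ns\bmod1)$ for $s\in[0,1]$, and $w_N(s)=25$ elsewhere.

Given integers $n_l\ge l$ and $N_l\ge1$, and numbers $\kappa_l\in(0,1]$, define on $I_l$
$$\beta_l=L^{-l}\,w_{N_l}\circ s_l,\qquad\phi=L^{-n_l}(\rho_1\circ s_l)\Big(\beta_l-\frac12\Big),\qquad\kappa=\kappa_l\,\rho_2\circ s_l .$$
Set $\phi=\kappa=0$ on the rest of $I$.

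Below, $C_l$ denotes constants which do not depend on $n_l$, $N_l$ or $\kappa_l$. If $r<\infty$, then $\|\phi|_{I_l}\|_{C^r}\le C_lL^{-n_l}N_l^r$. We take $N_l=\lceil c_lL^{n_l/r}\rceil$, with $c_l>0$ so small that this norm is at most $2^{-l}$ for all large $n_l$. If $r=\infty$, we take $N_l=1$, and $n_l$ so large that the $C^l$ norm is at most $2^{-l}$. In both cases $\phi$ is $C^r$. Likewise, there are $\kappa^0_l\in(0,1]$, independent of $n_l$, such that $\kappa$ is $C^\infty$ whenever $\kappa_l\le\kappa_l^0$ for all $l$.

Let $V$ be $\phi(x)\partial_y$ on $R^+$, multiplied by a cutoff in $y$ which equals $1$ on $[-\frac12,\frac12]$, and extended by zero. Then $f=f_0$ outside $R^+$, and $f(x,y)=(x,y+\phi(x))\in S^-$ at the points of $R^+$ with $|y|\le0.01$.

Extend the strip $[0.1,0.9]\times J\subset S^+$ to an annulus $A$ with $A\cap\cD=R^+$, and with $s=x$ on the strip. Extend $\kappa$ so that it equals $1$ near $0.1$ and $0.9$. This defines the \emph{main plug}.

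\paragraph{The surviving orbits.}
Call a full $f$-orbit \emph{looping} if it stays in $\cD$, is not trapped by the main plug, and visits $R^-$ infinitely often in both time directions. The visits to $R^-$ divide such an orbit into \emph{loops}. Each loop meets $R^+$ once, at a point whose abscissa lies in some $I_l$. We call $l$ the \emph{label} of the loop.

\begin{Lemma}\label{loops}
All loops of a looping orbit have the same label. The looping orbits with label $l$ form a compact set $\Lambda_l$. Each of their loops has $2n_l+2$ steps and delay $\tau_A(\kappa_l)$. The return map to $\Lambda_l\cap R^-$ is conjugate to the full shift on
$$K_l=2N_l\,(n_l-l+1)\,D^{n_l-l}$$
symbols.
\end{Lemma}

\begin{proof}
Let the $j$-th loop start at $(\xi_j,y_0)\in f(R^-)$, and let $l=l_j$ be its label. Note that $y_0\in[-0.35,-0.15]$ and $\xi_j\notin I$. The orbit visits $R^+_{i_1},\dots,R^+_{i_n}$ for some $n\ge1$, and reaches $(x_j,y)\in R^+$, where
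$$\xi_j=T_{i_1}\cdots T_{i_n}(x_j),\qquad y=T_{i_n}\cdots T_{i_1}(y_0).$$
Since $\kappa(x_j)>0$, the next step adds $L^{-n_l}b$ to $y$, where $b=\beta_l(x_j)-\frac12\in[-0.5,-0.49]$.

With $n'=\min\{n,n_l\}$, the new ordinate is $T_{i_n}\cdots T_{i_{n-n'+1}}(y')$, where
$$y'\in[-0.36,-0.15]\ \text{ if }n<n_l,\qquad y'\in[-0.51,-0.48]\ \text{ if }n>n_l,\qquad y'=y_0+b\ \text{ if }n=n_l .$$
The next $n'$ steps remove these $n'$ digits, and bring the orbit to a point of $S^-$ with ordinate $y'$. In the first two cases this point is outside $\cD$. So $n=n_l$, and the point is $(\xi_j,y_0+b)$, which must lie in $R^-$. The next loop therefore starts at ordinate $-\frac14-\xi_j$. In the same way $y_0=-\frac14-\xi_{j-1}$, and the formula for $f$ on $R^-$ gives
\begin{equation}\label{recursion}
\xi_{j-1}+\xi_j+\xi_{j+1}=\beta_l(x_j)\in L^{-l}[25,35].
\end{equation}

All the $\xi_i$ are positive, because the digits are non-negative. So each term $\xi$ on the left of \eqref{recursion} lies in $(0,35L^{-l}]$. Its first $l-1$ digits are then $0$, and its $l$-th digit exists and is $0$ or $10$. Hence $L^l\xi\in(0,1)\cup(10,11)$. By \eqref{recursion}, all three terms lie in $L^{-l}(10,11)$. Applying this to $j$ and to $j+1$ shows that $l_j=l_{j+1}$.

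It also follows that $L^l\beta_l(x_j)\in(30,33)$. So $x_j$ lies in one of the $2N_l$ intervals which $L^l\beta_l$ maps affinely onto $[29,34]$, and $\kappa=\kappa_l$ on these intervals. The word $i_1\dots i_{n_l}$ begins with $l-1$ zeros and the digit $10$, and no digit of $\Delta_2$ in it is followed by one of $\Delta_1$. There are $(n_l-l+1)D^{n_l-l}$ such words.

Conversely, choose for each $j\in\ZZ$ one such word and one such interval $U_j$. Write $\xi_j$ as the function of $x_j$ given by the word. Then \eqref{recursion} becomes the fixed point equation
$$x_j=(\beta_l|_{U_j})^{-1}(\xi_{j-1}+\xi_j+\xi_{j+1}),\qquad j\in\ZZ,$$
on $[0.4,0.6]^\ZZ$ with the supremum metric. We have $|\beta_l'|\ge5L^{-l}$ on $U_j$, so the right side is a contraction with ratio at most $\frac35L^{l-n_l}$. Its fixed point is unique, and depends continuously on the symbols in the product topology. By the computation above, it defines a looping orbit.
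\end{proof}

\paragraph{Choice of the parameters.}
We have
$$\log K_l\ge\log(n_l-l+1)+n_l\Big(\log D+\frac{\log L}r\Big)-C_l\ge\log(n_l-l+1)+2n_lh_0-C_l .$$
So for large $n_l$ we have $\log K_l>h_0\,(2n_l+2+\tau_A(\kappa_l^0))$. We then choose $\kappa_l<\kappa_l^0$ such that
\begin{equation}\label{tuning}
\frac{\log K_l}{2n_l+2+\tau_A(\kappa_l)}=h_0 .
\end{equation}

By \eqref{recursion}, the derivative of one loop in the coordinates $(\xi_j,\xi_{j-1})$ is
$$\begin{pmatrix}L^{n_l}\beta_l'(x_j)-1&-1\\1&0\end{pmatrix}.$$
It has determinant one, and norm at most $C_lL^{n_l}N_l\le C_lL^{n_l(1+1/r)}$. We take $n_l$ large enough that this is at most $L^{2n_l}$. Then all exponents of $f$ on $\Lambda_l$ lie in $[-\log L,\log L]$.

\paragraph{The remaining plugs.}
The sets $\Omega^\pm$ and $\Lambda_l$ stay at a uniform distance from $\partial\cD$. Indeed, on these sets the abscissas have absolute value at most $0.6$, and the ordinates lie in $[-0.76,0.01]$ at distance at least $4/L$ from $(10D+25)/L$. Their points in $R^+$ have abscissa in $[0.4,0.6]$. Their points in $R^-$ satisfy $|x|\le0.01$ and $|y+\frac34|\le0.01$.

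So the closure $\mathcal K$ of their union lies in the interior of $\cD$. Each point of $\Sigma\setminus\operatorname{int}\cD$ is interior to the trapped set of a plug whose annulus is small and disjoint from $\mathcal K$. By compactness, finitely many such plugs trap all of $\Sigma\setminus\operatorname{int}\cD$. We insert them together with the main plug, and obtain $X$.

An $f$-ergodic measure with $\int\tau\,d\nu<\infty$ is carried by orbits in $\cD\setminus Z$. If it charges $R^-$, Lemma \ref{loops} shows that it is carried by some $\Lambda_l$. Otherwise, by recurrence, it does not charge $R^+$ either, and it is carried by $\Omega^+$ or $\Omega^-$, where $\tau=0$. Lemma \ref{plug} and \eqref{tuning} now give
$$\htop(X)=\log D,\qquad\lambda^+(X)=\lambda^-(X)=\log L.$$

The uniform Bernoulli measure on $\Lambda_l$ gives an ergodic measure $\mu_l$ of $X$ with entropy $h_0$. Suppose that $\mu_l$ and $\mu_{l'}$ are homoclinically related. Then some orbit of $X$ is asymptotic to the suspension of $\Lambda_l$ in the past, and to that of $\Lambda_{l'}$ in the future. It is never trapped, so it defines a looping orbit. Its label is $l$ in the far past and $l'$ in the far future, so $l=l'$ by Lemma \ref{loops}. \qed

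\subsection{Proof of Theorem \ref{thmD}}

Take $V=0$, and let $f$ be a hyperbolic automorphism of $\Sigma=\mathbb T^2$. Passing to a power, we may assume that $f$ has a locally maximal horseshoe conjugate to the full shift on $2N$ symbols. Group the symbols in pairs. This gives a locally maximal set $\Lambda$ which is a disjoint union of $N$ full shifts on two symbols. Choose an open set $U\supset\Lambda$ with $\bigcap_{n\in\ZZ}f^n(\overline U)=\Lambda$, and a number $K$ with $\htop(f)/(1+K)<\log2$.

\paragraph{The plugs.}
Cover $\Sigma\setminus U$ by finitely many small closed rectangles $R_j$ with sides along the eigendirections. Extend each to an annulus $A_j$ disjoint from $\Lambda$, whose circles $s=\text{const}$ contain the unstable segments of $R_j$. We arrange that $R_j$ is disjoint from $\partial A_j$. Assign disjoint height intervals to the annuli.

Let $P_n$ be the set of $y$ with $f^{-1}y,\dots,f^{-n}y\in\overline U$, and let $P_0=\Sigma$. The backward orbit of a point of $\bigcap_nP_n$ converges to $\Lambda$. The points whose backward orbit converges to $\Lambda$ form a union of unstable lines. This union has zero area, by ergodicity of the area. Hence the compact sets $C_{j,n}=s(P_n\cap R_j)$ decrease to a nowhere dense set. Add one point of $s(R_j)$ to this set, and call the result $C_j$.

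We can choose $\kappa_j$ vanishing exactly on $C_j$, and such that
\begin{equation}\label{slow}
\tau_{A_j}(\kappa_j(s))\ge K(n+1)\qquad\text{for all }n\ge0\text{ and }s\in C_{j,n}.
\end{equation}
Indeed, on $s(R_j)$ take a series of bump functions with compact supports in the complement of $C_j$, whose positivity sets cover this complement. Each support meets only finitely many $C_{j,n}$, so sufficiently small coefficients give both smoothness and \eqref{slow}. Outside $s(R_j)$, extend by positive values.

Let $X$ be the resulting $C^\infty$ vector field. Its trapped set $Z$ is closed, nowhere dense, and contains a smooth circle.

\paragraph{The MMEs.}
Let $\nu$ be $f$-ergodic with $\nu(\Lambda)=0$. Then $\nu(\Sigma\setminus U)>0$. For $y\notin U$, let $n(y)+1$ be the first return time to $\Sigma\setminus U$ under $f^{-1}$. Then $y\in P_{n(y)}$, so \eqref{slow} and Kac's formula give
$$\int\tau\,d\nu\ge K\int_{\Sigma\setminus U}(n(y)+1)\,d\nu(y)=K .$$
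By Lemma \ref{plug}, the corresponding measure of $X$, if there is one, has entropy less than $\log2$.

On $\Lambda$ we have $\tau=0$. Therefore $\htop(X)=\log2$, and the ergodic MMEs are the suspensions of the $N$ uniform Bernoulli measures. Their roof function is constant, so they are not weakly mixing.

\paragraph{Topological mixing.}
The orbit segments from $(\Sigma\setminus Z)\times\{0\}$ to the next return are dense in $M$. Indeed, at a given height, the position of such a segment is either its initial point or the image of that point under a twist $(s,\theta)\mapsto(s,\theta+\Theta(s))$. The twist is a homeomorphism of the dense open subset $\{\kappa_j>0\}$ of $A_j$.

So, given non-empty open sets $O_1,O_2\subset M$, there are non-empty open sets $W_1,W_2\subset\Sigma$ and times $t_1,t_2$ with $\varphi^{t_i}(W_i\times\{0\})\subset O_i$.

The set $Z$ contains an arc transverse to both eigendirections. The forward iterates of each subarc become dense, and so do the backward iterates. Hence there are $y_0\in Z$ and $m,n\ge1$ with $f^{-m}y_0\in W_1$ and $f^ny_0\in W_2$. Let $W\subset W_1\cap f^{-(m+n)}W_2$ be a disc around $f^{-m}y_0$. The function
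$$T(y)=\sum_{i=0}^{m+n-1}\big(1+\tau(f^iy)\big)$$
is continuous from $W$ to $(0,\infty]$. It is infinite at $f^{-m}y_0$, and finite on a dense set. Since $W$ is connected, $T$ takes every sufficiently large real value. When $T(y)$ is finite, $\varphi^{T(y)}(y,0)\in W_2\times\{0\}$. Thus $\varphi^t(O_1)\cap O_2\ne\emptyset$ for all large $t$. \qed

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{reparam}]
Extend $g$ to a tubular neighborhood of $M$ by composing it with the normal projection. This does not change $\|Dg\|$ on $M$. Assume that the set to be covered is non-empty, and put $\ell=\ell(\gamma)$, $m=e^b\ell$ and $w=(g\circ\gamma)'$.

The derivative $w^{(q-1)}$ is the sum of $Dg_\gamma(\gamma^{(q)})$ and of terms which are multilinear, of degree at least two, in the derivatives of $\gamma$. Along $\gamma$ we have $\|Dg\|\le e^a+O(\ell^\alpha)$. Therefore
$$\Hol(w^{(q-1)})\le\tfrac1{10}e^a\ell+O(\ell^{1+\alpha})\le e^a\ell$$
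for small $\varepsilon$. Here the implicit constants depend on $g$, and we used that $e^a\ge\min_x\|Dg_x\|>0$.

Fix $c\le\frac13$ with $c^{r-1}\le\frac1{100}$. Cover $[-1,1]$ by at most $2e^d/c$ images of affine maps $\theta_0$ with $|\theta_0'|\le ce^{-d}$. For each of them write $w\circ\theta_0=P+R$, where $P$ is the Taylor polynomial of degree $q-1$ at $0$. Then
$$\Hol(R^{(q-1)})\le(ce^{-d})^{r-1}e^a\ell\le m/100.$$
Hence $\|R\|_\infty\le m/100$ and $|R|_*\le m/100$.

At the points to be covered, \eqref{straight} gives $0.3\,m\le|w|\le m$, so $m/4<|P|<2m$. Since $|P|^2$ is a polynomial of degree at most $2q-2$, the subset of $[-1,1]$ where $m/4\le|P|\le2m$ has at most $4q$ components. Parametrize each non-degenerate component by an affine map $\theta_1$. All norms on polynomials of degree less than $q$ are equivalent, so $|P\circ\theta_1|_*\le C'm$, with $C'$ depending only on $r$. Thus $v=w\circ\theta_0\circ\theta_1$ satisfies
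$$m/5\le|v|\le3m,\qquad|v|_*\le(C'+1)m .$$

Finally, cut $[-1,1]$ into $C''$ equal parts, parametrized by maps $\theta_2$. Since $|v\circ\theta_2|_*\le|\theta_2'|^\alpha|v|_*$, we can choose $C''$ depending only on $r$ so that $|v\circ\theta_2|_*\le m/50$. For $\theta=\theta_0\circ\theta_1\circ\theta_2$, the curve $g\circ\gamma\circ\theta$ has derivative $\theta'\cdot(v\circ\theta_2)$. So it is bounded, and its size is at most $3mce^{-d}\le e^{b-d}\ell$. There are at most $8qC''c^{-1}e^d$ maps $\theta$.
\end{proof}

\end{document}
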